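# GUE statistics for the zeros of L-functions of large rank over a fixed function field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zeros of L-functions are expected to have the same local statistics as eigenvalues of large random unitary matrices. Katz and Sarnak proved this for families over function fields when the size of the constant field tends to infinity first. Over a fixed global field, the known results restrict the Fourier support of the test function. We fix any curve of genus at least two over any finite field, and consider the everywhere unramified cuspidal representations of $\mathrm{GL}_n$ over its function field. We show that, as $n\to\infty$, the zeros of almost all of their L-functions follow the sine process. In particular, the correlations of all orders and the consecutive spacings have GUE limits. The main ingredient is a large sieve inequality that comes from the Harder–Narasimhan filtration.

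## 1. Introduction

The GUE conjecture, or Montgomery–Odlyzko law, predicts that the zeros of an L-function, rescaled to unit mean spacing, are locally distributed as the sine process. For the Riemann zeta function, and assuming the Riemann hypothesis, Montgomery [Mo] computed the pair correlation for test functions with Fourier support in $(-1,1)$. Rudnick and Sarnak [RS] treated all correlations and more general L-functions under a similar restriction. Averaging over a family enlarges the permitted support [ILS, CLLR]. No bounded range of support determines the spacing distribution, however, because processes supported on a lattice mimic the sine process in any such range [LR].

Over function fields the zeros come from eigenvalues of Frobenius. Katz and Sarnak [KS] proved the GUE law for almost all members of several families, letting the size $q$ of the constant field tend to infinity before the conductor. They conjectured that the limit in $q$ is unnecessary. For fixed $q$, the results again have restricted support; see for example [Ru, ERR]. Homological stability has given moment asymptotics for large fixed $q$ [BDPW, MPPR], and statistics of low-lying zeros in a range that grows with $q$ [Wa]. For a given $q$ this range is still bounded.

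We study the family of all everywhere unramified cuspidal representations of $\mathrm{GL}_n$ over the function field of a curve of genus $g\ge2$. By L. Lafforgue's theorem [Laf], these correspond to irreducible local systems of rank $n$ on the curve. They were counted by Drinfeld [Dr] for $n=2$ and by Yu [Yu] in general. Each of their L-functions has $(2g-2)n$ zeros per period.

We prove the GUE law for almost all members of this family as $n\to\infty$, with the curve and $q$ fixed. We know of no earlier proof of the unrestricted GUE law for a family over a fixed global field. The number of zeros grows here through the rank, and we make no claim about families of fixed rank, such as the hyperelliptic ensemble.

The proof uses the Fourier expansion of cusp forms [Shl] in the geometric form of [Lau, FGKV], and Harder's observation that cusp forms vanish on very unstable bundles [Ha]. From these we derive a large sieve inequality that is valid for Hecke polynomials whose length is any fixed power of the conductor. We compare with the unitary group through Schur functions, as Diaconis and Shahshahani do [DS]. This gives only upper bounds, but we show that sharp upper bounds characterize the sine process. In that step we encode point processes by random Herglotz functions, as in [AW]. Finally, we remove harmonic weights by a short approximation to the adjoint L-value, in the spirit of Kowalski and Michel [KM].

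Section 2 contains the precise statement and a plan of the proof.

## 2. Setting and the main result

We describe the family in Section 2.1 and the limiting process in Section 2.2. The theorem is in Section 2.3.

### 2.1. Cusp forms and their zeros

Fix a smooth, projective, geometrically connected curve $X$ of genus $g\ge 2$ over $\mathbb F_q$. The letter $x$ denotes a closed point of $X$ when it appears with a degree or a Satake class. Constants $C,c>0$ may depend on $X$ and may change from line to line.

Let $\mathcal A_n$ be the set of unitary, everywhere unramified, cuspidal automorphic representations of $\mathrm{GL}_n$ over $\mathbb F_q(X)$. By [Laf], the Satake classes $\pi_x$ of $\pi\in\mathcal A_n$ lie in $U(n)$. For $|z|=1$, the *twist* of $\pi$ by $z$ has Satake classes $z^{\deg x}\pi_x$. Let $e(\pi)$ be the number of twists that fix $\pi$. The set $\mathcal A_n$ is a finite union of twist orbits. We write $d\pi$ for the twist-invariant measure that gives the orbit of $\pi$ mass $1/e(\pi)$.

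Fix an idele of degree one. Let $\mathcal F_n\subset\mathcal A_n$ be the finite set of representations whose central character is trivial on it. The orbit of $\pi$ contains $n/e(\pi)$ elements of $\mathcal F_n$.

An *isobaric sum* $\Pi=\pi_1\boxplus\dots\boxplus\pi_r$, with $\pi_i\in\mathcal A_{n_i}$, has rank $\sum n_i$ and Satake classes $\Pi_x=\bigoplus\pi_{i,x}$. Put
$$L(u,\Pi\times\tilde\Pi')=\prod_x\det\big(1-u^{\deg x}\,\Pi_x\otimes\overline{\Pi'_x}\big)^{-1}.$$
If the ranks are $a$ and $b$, the theorems of Lafforgue [Laf] and Deligne [De] give
$$L(u,\Pi\times\tilde\Pi')=\frac{\prod_\theta(1-\sqrt q\,\theta u)}{\prod_v(1-vu)(1-qvu)},\qquad |\theta|=|v|=1, \tag{2.1}$$
where $\#\{v\}\le ab$ and $\#\{\theta\}=(2g-2)ab+2\#\{v\}$. For two cuspidal representations in different orbits there are no $v$. For $\Pi=\Pi'=\pi$ cuspidal, the $v$ are the $e(\pi)$-th roots of unity.

In particular, for $n\ge2$ the standard L-function of $\pi\in\mathcal A_n$ is
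$$\prod_x\det(1-q^{-s\deg x}\pi_x)^{-1}=\det(1-q^{1/2-s}\Theta_\pi),\qquad \Theta_\pi\in U(N),\quad N=(2g-2)n .$$
Its rescaled zeros, counted with multiplicity, form the $N$-periodic configuration
$$\mathcal X_\pi=\{y\in\mathbb R:\ e^{2\pi iy/N}\text{ is an eigenvalue of }\Theta_\pi\}. \tag{2.2}$$

### 2.2. The sine process

We give the space of locally finite multisets in $\mathbb R$ the vague topology. The sine process $\mathrm{Sine}$ is the point process with correlation functions
$$R_r(y_1,\dots,y_r)=\det\left(\frac{\sin\pi(y_i-y_j)}{\pi(y_i-y_j)}\right)_{i,j\le r}.$$
It is simple, stationary and ergodic, and it is the limit in law of (2.2) for a Haar random unitary matrix; see [So2].

Call a Borel function $F$ on configurations *admissible* if it is continuous at $\mathrm{Sine}$-almost every configuration and, for some $M$,
$$|F(\mathcal X)|\le M\big(1+\#(\mathcal X\cap[-M,M])\big)^M .$$

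### 2.3. The main theorem

**Theorem 2.1.** *For every curve $X$ as above and every admissible $F$,*
$$\lim_{n\to\infty}\frac1{|\mathcal F_n|}\sum_{\pi\in\mathcal F_n}\left|\frac1N\int_0^NF(\mathcal X_\pi-t)\,dt-\mathbb E\,F(\mathrm{Sine})\right|=0 .$$

Taking $F$ to be a sum over the points in $[0,1)$ gives the classical statistics.

**Corollary 2.2.** *Let $\pi$ be uniform in $\mathcal F_n$. The following limits hold in probability.*

1. *For $r\ge2$ and every $f\in C_c(\mathbb R^{r-1})$,*
$$\frac1N\sum f(y_2-y_1,\dots,y_r-y_1)\longrightarrow\int_{\mathbb R^{r-1}} f(y)\,R_r(0,y)\,dy .$$
*The sum is over $r$-tuples of points of $\mathcal X_\pi$ with distinct labels and $y_1\in[0,N)$.*
2. *The empirical distribution of consecutive spacings in a period of $\mathcal X_\pi$ tends to the GUE spacing distribution.*
3. *The proportion of simple zeros tends to $1$.*

In Section 3 we deduce Theorem 2.1 from five propositions. The two about unitary matrices are proved in Section 4, the large sieve in Section 5, and the two about harmonic weights in Section 6.

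## 3. Cusp forms and unitary matrices

### 3.1. Hecke polynomials and harmonic weights

Let $\Lambda$ be the algebra of symmetric functions over $\mathbb C$ with the Hall inner product [Mac]. The Schur functions $s_\lambda$ are orthonormal. Polynomials in the $p_k/\sqrt k$ have the same inner products as polynomials in independent standard complex Gaussians.

Let $\mathbf H=\bigotimes_x\Lambda$. It has the orthonormal basis $s_D=\bigotimes_x s_{\lambda(x)}$, where $D=(\lambda(x))_x$ is a family of partitions, almost all empty. We give $s_D$ the degree $|D|=\sum|\lambda(x)|\deg x$. An element $T\in\mathbf H$ has a value $T(\Pi)$ at the Satake classes of $\Pi$. Cauchy's identity gives
$$L(u,\Pi\times\tilde\Pi')=\sum_Ds_D(\Pi)\overline{s_D(\Pi')}\,u^{|D|}. \tag{3.1}$$

If $\Pi$ is a sum of $r$ distinct cuspidal representations, put
$$L^*(\Pi)=\lim_{u\to1/q}(1-qu)^rL(u,\Pi\times\tilde\Pi)>0.$$
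The *harmonic measure* on $\mathcal A_n$ is
$$d\omega_n(\pi)=\frac{q^{-(g-1)n^2}}{q-1}\,\frac{d\pi}{L^*(\pi)} .$$
It is twist invariant, so homogeneous elements of different degrees are orthogonal for it.

**Proposition 3.1 (large sieve).**

(a) *If $T\in\mathbf H$ has degree at most $d$, then*
$$\int|T|^2d\omega_n\le q^h\|T\|^2,\qquad h=\min\{1+d,\ (1+d/n)^2\}.$$
*For every $C_0$ there is $\delta>0$ such that one may also take $h=1+(1-\delta)d$ when $n\ge 2$ and $d\le C_0n^2$.*

(b) *There are numbers $0\le a_n(T)\le\|T\|^2$ with the following property. For every $A$ there are an integer $B$ and a constant $C_A$ such that, whenever $\deg T\le An$,*
$$a_n(T)\le a_{n'}(T)\quad\text{for all }n'\ge n+B,$$
$$\int|T|^2d\omega_n\le a_n(T)+C_A\big(a_{n+B}(T)-a_n(T)\big).$$

**Proposition 3.2.** *We have $\omega_n(\mathcal A_n)\le 1$ and $\omega_n(\mathcal A_n)\to1$.*

**Proposition 3.3.** *There is $s>1$ such that $\int L^*\,d\omega_n\ge c$ and $\int(L^*)^s\,d\omega_n\le C$ for all large $n$.*

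### 3.2. Local polynomials

We evaluate symmetric functions at the eigenvalues of a unitary matrix, so that $p_k=\operatorname{tr}\Theta^k$. Put
$$S_f=\frac1N\sum_{k\ge1}f(k/N)\,p_k .$$
A *local polynomial* is a sequence $\Phi_N=Q(S_{f_1},\dots,S_{f_l})\in\Lambda$, where the polynomial $Q$ and the functions $f_i\in C_c^\infty(0,\infty)$ are fixed. No complex conjugates occur in $Q$. We write $\mathbb E_N$ for expectation under Haar measure on $U(N)$.

**Proposition 3.4.** *For every local polynomial, the limit $V(\Phi)=\lim\mathbb E_N|\Phi_N|^2$ exists. Moreover, with $N=(2g-2)n$, there are $T_n\in\mathbf H$ of degree $O_\Phi(n)$ such that $\|T_n\|^2\to V(\Phi)$ and*
$$T_n(\pi)=\Phi_N(\Theta_\pi)\qquad\text{for all }\pi\in\mathcal A_{n'},\ 2\le n'\le n .$$

In the next statement the matrices may have size $N'$ slightly less than $N$. We still define $S_f$ and the configuration (2.2) with the scale $N$.

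**Proposition 3.5.** *Along a sequence $N\to\infty$, let $\nu_N$ be measures on conjugacy classes of unitary matrices of sizes $N'\in[N-o(N),N]$. Assume that:*

(i) *$\nu_N$ is invariant under $\Theta\mapsto z\Theta$ for $|z|=1$, and its mass tends to $1$;*

(ii) *$\int|p_k|^2d\nu_N\le Ck$ for $1\le k\le N$;*

(iii) *$\limsup\int|\Phi_N|^2d\nu_N\le V(\Phi)$ for every local polynomial.*

*Then the configuration (2.2) converges in law to $\mathrm{Sine}$, and $\int|\Phi_N|^2d\nu_N\to V(\Phi)$ for every local polynomial.*

### 3.3. Proof of Theorem 2.1

Let $J=\lfloor\sqrt n\rfloor$, and let $\bar\omega_n$ be the average of $\omega_{n'}$ over $n-2J<n'\le n-J$. We view $\omega_n$ and $\bar\omega_n$ as measures on the classes $\Theta_\pi$. Both satisfy (i), by Proposition 3.2. Taking the logarithm of the Euler product gives
$$\operatorname{tr}\Theta_\pi^k=-q^{-k/2}\sum_{\deg x\mid k}\deg x\cdot\operatorname{tr}\pi_x^{k/\deg x}. \tag{3.2}$$
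The right side is the value of an element of $\mathbf H$ of degree $k$ and squared norm $k\sigma_k$, where
$$\sigma_k=q^{-k}\,|X(\mathbb F_{q^k})|=1+O(q^{-k/2}).$$
So both measures satisfy (ii), by Proposition 3.1(a).

Fix a local polynomial and let $T=T_n$ be given by Proposition 3.4. Choose $A$ with $\deg T\le An/2$. We average Proposition 3.1(b) over $n'$. The differences telescope, and $a_{n'}(T)\le a_n(T)$ once $J\ge B$. Hence
$$\int|\Phi_N|^2d\bar\omega_n\le a_n(T)+\frac{C_AB}{J}\|T\|^2\le V(\Phi)+o(1). \tag{3.3}$$
Thus Proposition 3.5 applies to $\bar\omega_n$, and the left side of (3.3) tends to $V(\Phi)$. This forces $\|T\|^2-a_n(T)\to0$. Proposition 3.1(b) at rank $n$ now gives
$$\int|\Phi_N|^2d\omega_n\le a_n(T)+C_A\big(\|T\|^2-a_n(T)\big)=V(\Phi)+o(1).$$
By Proposition 3.5 again, $\mathcal X_\pi$ converges in law to $\mathrm{Sine}$ under $\omega_n$.

Next, majorize the indicator of $[-M,M]$ by a nonnegative Schwartz function with compactly supported Fourier transform. Poisson summation bounds $\#(\mathcal X_\pi\cap[-M,M])$ by $O_M(1)+2|S_f|$, with $f$ bounded and of bounded support. Proposition 3.1(a) and (3.2), applied to powers of $S_f$, show that each moment of this count under $\omega_n$ is bounded in $n$.

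Let $G(\pi)$ be the absolute value in Theorem 2.1. By the triangle inequality, twist invariance, convergence in law and the moment bounds, for every $R>0$,
$$\limsup_n\int G\,d\omega_n\le\mathbb E\left|\frac1R\int_0^RF(\mathrm{Sine}-t)\,dt-\mathbb E\,F(\mathrm{Sine})\right| .$$
The right side tends to $0$ as $R\to\infty$, by the ergodic theorem. The moment bounds then give $\|G\|_{L^p(\omega_n)}\to0$ for every finite $p$. Since $G$ is constant on orbits, its average over $\mathcal F_n$ equals
$$\int G\,L^*d\omega_n\Big/\int L^*d\omega_n .$$
This tends to $0$ by Hölder's inequality and Proposition 3.3. ∎

## 4. Local statistics of unitary matrices

Let $\mathsf P_N$ be the orthogonal projection of $\Lambda$ onto the span of the $s_\lambda$ with at most $N$ rows. The other Schur functions vanish on $U(N')$ for every $N'\le N$. Orthogonality of characters gives
$$\mathbb E_N|\Phi|^2=\|\mathsf P_N\Phi\|^2\le\|\Phi\|^2 . \tag{4.1}$$

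### 4.1. Proof of Proposition 3.4

The joint cumulant of $\operatorname{tr}\Theta^{k_1},\dots,\operatorname{tr}\Theta^{k_l}$ on $U(N')$ vanishes unless $\sum k_i=0$. In that case it is a fixed linear combination of terms $(N'-\max+\min)_+$, where the maximum and minimum are over certain partial sums of the $k_i$ [So1]. The joint cumulants of the $S_f$ and their conjugates are therefore Riemann sums. They converge, to the same limits, whenever $N'/N\to1$. So $V(\Phi)$ exists, and by (4.1)
$$\|(\mathsf P_{N+j}-\mathsf P_N)\Phi_N\|\to0\qquad\text{for each fixed }j. \tag{4.2}$$

Let $\iota:\Lambda\to\mathbf H$ be the algebra homomorphism sending $p_k$ to the element in (3.2). Put $\Psi_N=\mathsf P_N\Phi_N$ and $T_n=\iota\Psi_N$. The statements about the degree and the values of $T_n$ follow from the definition. It remains to show that $\|\iota\Psi_N\|^2-\|\Psi_N\|^2\to0$.

For a partition $\rho$ write $z_\rho=\|p_\rho\|^2$. The elements $\iota p_\rho$ are orthogonal, with squared norms $z_\rho\prod_i\sigma_{\rho_i}$. Let $p_j^\perp=j\,\partial/\partial p_j$. The binomial theorem, applied to each monomial, gives
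$$\|\iota\Psi\|^2=\sum_\rho z_\rho^{-1}\prod_i(\sigma_{\rho_i}-1)\ \|p_\rho^\perp\Psi\|^2\qquad(\Psi\in\Lambda). \tag{4.3}$$

Let $r=\deg Q$, and let $\Lambda_r$ be the span of the $s_\lambda$ whose Durfee square has side at most $r$. By the Murnaghan–Nakayama rule, $\Phi_N$ and $\Psi_N$ lie in $\Lambda_r$, and $p_j^\perp$ preserves $\Lambda_r$. The Maya diagram of such a $\lambda$ differs from that of the empty partition in at most $2r$ places. Hence at most $2r+j$ ribbons of length $j$ can be added to $\lambda$, and at most $2r$ can be removed. By Schur's test, $p_j^\perp$ has norm at most $2r+j$ on $\Lambda_r$.

For $\Psi=\Psi_N$, the terms of (4.3) are therefore dominated, up to the bounded factor $\|\Psi_N\|^2$, by the terms of a series with sum
$$\exp\sum_{j\ge1}\frac{|\sigma_j-1|(2r+j)^2}{j}<\infty .$$
It is thus enough to prove that $\|p_j^\perp\Psi_N\|\to0$ for each $j$. Since $p_j^\perp$ removes at most $j$ rows and adds none,
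$$p_j^\perp\Psi_N=\mathsf P_Np_j^\perp\Phi_N-\mathsf P_Np_j^\perp(\mathsf P_{N+j}-\mathsf P_N)\Phi_N .$$
The first term is zero for large $N$, because the $f_i$ vanish near $0$. The second tends to zero by (4.2). ∎

### 4.2. Proof of Proposition 3.5

We may normalize $\nu_N$ to have mass one. Write $\mathcal X$ for the configuration. By (i) it is stationary, with intensity at most $1$. If $f$ is a Schwartz function supported in $(0,\infty)$, Poisson summation gives
$$S_f=\sum_{y\in\mathcal X}\hat f(y),\qquad \hat f(y)=\int f(\alpha)e^{2\pi i\alpha y}d\alpha,\qquad\text{so}\quad\int|S_f|\,d\nu_N\le\|\hat f\|_1 . \tag{4.4}$$
For $\operatorname{Im}z>0$ put $f_z(\alpha)=e^{2\pi i\alpha z}$ and
$$m(z)=\frac{N'}N+2S_{f_z}=\frac1N\sum_{y\in\mathcal X\cap[0,N)}\frac{1+e^{2\pi i(z+y)/N}}{1-e^{2\pi i(z+y)/N}} .$$
This function is holomorphic with nonnegative real part. The boundary measure of $\operatorname{Re}m$ is the counting measure of $-\mathcal X$. For such functions, locally uniform convergence implies vague convergence of the boundary measures.

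*Step 1: passing to the limit.* Use a smooth partition of unity to write $f_z=f^-+f^A+f^+$ on $[0,\infty)$. Here $f^-$ is bounded by $1$ and supported in $[0,2/A]$, the function $f^A$ lies in $C_c^\infty(0,\infty)$, and $f^+$ is supported in $[A,\infty)$ and tends to $0$ in the Schwartz space as $A\to\infty$.

By (i) and (ii), $\int|S_{f^-}|^2d\nu_N=O(A^{-2})$. Together with (4.4), this shows that $S_{f^A}-S_{f_z}\to0$ in $L^1(\nu_N)$ as $A\to\infty$, uniformly in $N$. For Haar measure the same holds in every $L^p$, because (4.1) gives
$$\mathbb E_N|S_f|^{2l}\le l!\,\Big(N^{-2}\sum_kk\,|f(k/N)|^2\Big)^l . \tag{4.5}$$

In particular $m(i)$ is tight, and so is the random function $m$, by Montel's theorem. Pass to a subsequence along which its laws under $\nu_N$ and under Haar measure converge, to $\nu$ and $\nu_*$ respectively. Under both limits the boundary measure is a locally finite counting measure.

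Let $Q$ be a polynomial in finitely many values $m(z_i)$. Apply (iii) with each $m(z_i)$ replaced by the corresponding $1+2S_{f^A}$, and let $A\to\infty$. On the left, first truncate $|Q|^2$ at a fixed level and then remove the truncation. On the right, use (4.5). We obtain
$$\int|Q|^2d\nu\le\int|Q|^2d\nu_* . \tag{4.6}$$

By (4.5) and (4.6), $|m(z)|$ has all exponential moments under both laws. Taylor expansion therefore extends (4.6) to the algebra $\mathcal E$ generated by the bounded variables $e^{-tm(z)}$ with $t\ge0$.

*Step 2: the inequality is an equality.* The Hermitian form
$$\mathcal D(\Phi,\Psi)=\int\Phi\overline\Psi\,d\nu_*-\int\Phi\overline\Psi\,d\nu$$
is positive semidefinite on $\mathcal E$, and hence on its closure in $L^2(\nu+\nu_*)$. Write $\mathcal D(\Phi)=\mathcal D(\Phi,\Phi)$, and note that $\mathcal D(1)=0$.

Suppose that $\Phi\in\mathcal E$ and $\mathcal D(\Phi)=0$. For $0<\epsilon<\operatorname{Im}z$, let $K_\epsilon(y)\,dy$ be harmonic measure from $z$ on the line $\mathbb R+i\epsilon$. Poisson's formula for the bounded holomorphic function $e^{-tm}$, and convexity of $\mathcal D$, give
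$$\mathcal D\big(\Phi\, e^{-tm(z)}\big)\le\int\mathcal D\big(\Phi\, e^{-tm(y+i\epsilon)}\big)K_\epsilon(y)\,dy .$$
Let $\epsilon\to0$. The kernels $K_\epsilon$ converge in $L^1$. Also $|e^{-tm(y+i\epsilon)}|\to1$ for every $y$ outside the discrete support of the boundary measure. By Fubini's theorem and dominated convergence, the right side tends to $\mathcal D(\Phi)=0$.

By induction, $\mathcal D$ vanishes on every product of generators. By the Cauchy–Schwarz inequality it vanishes on $\mathcal E\times\mathcal E$. So the bounded variables $e^{-tm(z)}$ have the same mixed moments under $\nu$ and $\nu_*$, and hence $\nu=\nu_*$. Taking boundary measures, we see that $\mathcal X$ converges in law to $\mathrm{Sine}$.

Finally, by (4.4) and the bound on the intensity, $\Phi_N$ has the same limit law under $\nu_N$ as under Haar measure. Condition (iii) for $\Phi_N^2$ makes $|\Phi_N|^2$ uniformly integrable. This proves the last assertion. ∎

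## 5. Derivation of the large sieve

### 5.1. Whittaker functions on vector bundles

Unramified automorphic functions on $\mathrm{GL}_n$ are functions on the isomorphism classes of vector bundles $E$ of rank $n$ on $X$, with $E$ given mass $1/|\mathrm{Aut}\,E|$. A function is cuspidal if it sums to zero over the extensions in $\mathrm{Ext}^1(E'',E')$, for all nonzero bundles $E',E''$ of total rank $n$. Let $\Omega$ be the canonical bundle, and put
$$d(E)=\deg E-(g-1)n(n-1),\qquad h(E)=\dim\mathrm{Hom}(\Omega^{n-1},E).$$
A *pair* is a bundle $E$ with a nonzero map $\xi:\Omega^{n-1}\to E$. Functions on isomorphism classes of pairs have the norm
$$\|w\|^2=\sum_E|\mathrm{Aut}\,E|^{-1}\sum_{\xi\neq 0}|w(E,\xi)|^2.$$

Suppose that every partition in $D$ has at most $n$ rows. Put $D_i=\sum_x\lambda_i(x)\,x$ and $M_i=\Omega^{i-1}(D_i)$. A *$D$-flag* on $E$ is a complete flag of subbundles, together with identifications of its successive quotients with $M_n,\dots,M_1$, starting from the line subbundle. It determines a map $\xi:\Omega^{n-1}\to M_n\to E$. It also determines $n-1$ extension classes, which we send to $\mathbb F_q$ by
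$$\mathrm{Ext}^1(M_i,M_{i+1})=H^1(\Omega(D_{i+1}-D_i))\to H^1(\Omega)=\mathbb F_q .$$
Let $\tau$ be the sum of their images, and fix a nontrivial character $\psi$ of $\mathbb F_q$. Define
$$w_{n,D}(E,\xi)=V_D^{-1/2}\sum_{D\text{-flags inducing }\xi}\psi(\tau),\qquad V_D=\prod_{i<j}q^{-\chi(M_j\otimes M_i^{-1})},$$
where $\chi$ is the Euler characteristic. This function has finite support, on which $d(E)=|D|$.

Set $w_{n,D}=0$ if some partition in $D$ has more than $n$ rows. Extend $s_D\mapsto w_{n,D}$ to a linear map $T\mapsto w_n(T)$. For fixed $T$, define a measure on bundles of rank $n$ by
$$\mathfrak m_n(E)=|\mathrm{Aut}\,E|^{-1}\sum_{\xi\ne0}|w_n(T)(E,\xi)|^2 .$$

**Lemma 5.1.** *The $w_{n,D}$ with at most $n$ rows are orthonormal. For $n\ge 2$, the restriction of $w_n(T)$ to the pairs whose cokernel is a given vector bundle $\bar E$ has squared norm $\mathfrak m_{n-1}(\bar E)$.*

*Proof.* Such pairs are given by classes $\varepsilon\in\mathrm{Ext}^1(\bar E,\Omega^{n-1})$, each class having mass
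$$\big(|\mathrm{Aut}\,\bar E|\cdot|\mathrm{Hom}(\bar E,\Omega^{n-1})|\big)^{-1}.$$
This Ext group is Serre dual to $\mathrm{Hom}(\Omega^{n-2},\bar E)$. Only those $D$ with $D_n=0$ contribute on these pairs, and the definition gives
$$w_n(T)(E,\xi)=q^{\chi(\bar E^\vee\otimes\Omega^{n-1})/2}\sum_{\bar\xi\ne0}\psi(\langle\varepsilon,\bar\xi\rangle)\,w_{n-1}(T)(\bar E,\bar\xi).$$
The second assertion is now Plancherel's formula in $\varepsilon$.

We prove the first by induction on $n$. For $n=1$, $w_{1,D}$ is the indicator that $\xi$ has divisor $D_1$, and it has norm one. In general, $\xi$ has divisor $D_n$ on the support of $w_{n,D}$, so different values of $D_n$ give disjoint supports. Tensoring by $\mathcal O(-D_n)$ reduces us to $D_n=0$, where the second assertion applies. ∎

The number $V_D$ is the total mass of $D$-flagged bundles. It is a constant multiple of the inverse modular character of the Borel subgroup at the torus element given by the $M_i$. If $\varphi$ is a Hecke eigenfunction with parameter $\Pi$, then $V_D^{-1/2}\langle\varphi,w_{n,D}\rangle$ is its Whittaker coefficient at that element. Shintani's formula [Shn, CS] therefore reads
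$$\langle w_n(T),\varphi\rangle=T(\Pi)\,\beta(\varphi),\qquad \beta(\varphi)=\langle w_{n,\emptyset},\varphi\rangle . \tag{5.1}$$
The opposite convention for Satake parameters replaces $\Pi$ by its contragredient, which changes none of our measures. The Fourier expansion [Shl] says that a cusp form, viewed as a function on pairs, lies in each degree in the span of the $w_{n,D}$.

Define the Poincaré series $P_T(E)=\sum_{\xi\ne0}w_n(T)(E,\xi)$. Let $\kappa_n$ be the measure on isobaric sums of rank $n$ given by
$$d\kappa_n(\Pi)=\frac{q^{-(g-1)n^2}}{(q-1)\,r!}\ \frac{d\pi_1\cdots d\pi_r}{L^*(\Pi)}, \tag{5.2}$$
summed over all $r\ge1$ and all compositions $n=n_1+\dots+n_r$. Its cuspidal part is $\omega_n$. The next lemma is the spectral side of the Kuznetsov formula; compare [LM].

**Lemma 5.2.** *We have $\|P_T\|^2=(q-1)\int|T|^2d\kappa_n$. The cuspidal projection of $P_T$ has squared norm $(q-1)\int|T|^2d\omega_n$.*

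*Proof.* We use Langlands' spectral decomposition [MW2] and record the normalizations. Note that $\langle P_T,\varphi\rangle=\langle w_n(T),\varphi\rangle$.

For a cusp form $\varphi$ in $\pi$, let $\mathfrak n(\varphi)$ be the mean over $d$ of $\sum_{d(E)=d}|\varphi(E)|^2/|\mathrm{Aut}\,E|$. The Plancherel measure on the orbit of $\pi$ is $d\pi/\mathfrak n(\varphi)$. By the Fourier expansion and (5.1),
$$\sum_{d(E)=d}\frac{|\varphi(E)|^2\,(q^{h(E)}-1)}{|\mathrm{Aut}\,E|}=|\beta(\varphi)|^2\sum_{|D|=d}|s_D(\pi)|^2 .$$
For large $d$, Riemann–Roch gives $h(E)=d-(g-1)n^2$ on the support of $\varphi$. Dividing by $q^d$, averaging over $d$ and using (3.1), we get
$$|\beta(\varphi)|^2/\mathfrak n(\varphi)=q^{-(g-1)n^2}/L^*(\pi).$$
This proves the second assertion.

Noncuspidal discrete representations of general linear groups are not generic, by the classification in [MW1]. So only Eisenstein series $\mathrm{Eis}$ induced from cusp forms $\varphi_1,\dots,\varphi_r$ contribute further. Put $b=\sum_{i<j}n_in_j$. The integral points of the unipotent radical have volume $q^{-(g-1)b}$ when its adelic quotient has volume one. With our measure on bundles, the Plancherel measure is consequently
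$$\frac{q^{-(g-1)b}}{r!}\prod_i\frac{d\pi_i}{\mathfrak n(\varphi_i)} .$$
The formula for the Whittaker coefficient of an Eisenstein series [CS, Shd] becomes
$$|\beta(\mathrm{Eis})|^2=q^{-(g-1)b}\prod_i|\beta(\varphi_i)|^2\prod_{i<j}|L(q^{-1},\pi_i\times\tilde\pi_j)|^{-2}.$$
The product of these two expressions is $(q-1)\,d\kappa_n$. ∎

### 5.2. The support of cusp forms

List the Harder–Narasimhan slopes of $E$, each repeated according to rank, as $\mu_1(E)\ge\dots\ge\mu_n(E)$. Let $\mathcal C_n$ be the set of bundles with $\mu_i-\mu_{i+1}\le2g-2$ for all $i$.

Cuspidal functions vanish outside $\mathcal C_n$ [Ha]. Indeed, at a larger gap the corresponding subbundle $E'$ satisfies $\mathrm{Ext}^1(E/E',E')=0$ by Serre duality, so the cuspidality relation has a single term.

**Lemma 5.3.** *Let $E\in\mathcal C_n$ have $h=h(E)\ge1$ and $d=d(E)$. Then $\mu_1\le(2g-2)(n-1)+d/n$, and $h$ is at most each of the exponents in Proposition 3.1(a).*

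*Proof.* Put $y_i=\mu_i-(2g-2)(n-1)$. The numbers $y_i+(2g-2)(i-1)$ are nondecreasing and have sum $d$. Hence $y_1\le d/n$.

A semistable bundle of slope $y$ has no sections if $y<0$. If $y\ge0$, its space of sections has dimension at most $y+1$ times its rank, as one sees by twisting down by $\lfloor y\rfloor+1$ geometric points. Let $r$ be the number of $i$ with $y_i\ge0$. Then $r\ge1$ and
$$h\le r+\sum_{i\le r}y_i\le r(1+d/n). \tag{5.3}$$
The monotonicity above also gives
$$d\ge\sum_{i\le r}y_i+(2g-2)(r-1)(n-r/2)\ge\sum_{i\le r}y_i+n(r-1).$$
Thus $r\le1+d/n$, and so $h\le(1+d/n)^2$. Moreover
$$d\ge h-1+(n-1)(r-1), \tag{5.4}$$
and so $h\le1+d$.

Finally, let $n\ge2$ and $d\le C_0n^2$, and put $c_0=1/(2+2C_0)$. By (5.3) and $r\ge1$,
$$(n-1)(r-1)\ge c_0(h-1-d/n).$$
Inserting this in (5.4) gives $h-1\le d\,(1+c_0/2)/(1+c_0)$. ∎

### 5.3. Proof of Proposition 3.1

The cuspidal projection of $P_T$ is unchanged if we first restrict $P_T$ to $\mathcal C_n$. Lemma 5.2 and the Cauchy–Schwarz inequality in $\xi$ therefore give
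$$\int|T|^2d\omega_n\le\sum_{E\in\mathcal C_n}\frac{q^{h(E)}-1}{q-1}\,\mathfrak m_n(E). \tag{5.5}$$
The total mass of $\mathfrak m_n$ is at most $\|T\|^2$. So part (a) follows from Lemma 5.3.

For part (b), define $a_n(T)=\mathfrak m_n\{h=1\}$. Consider an extension $E$ of a bundle $\bar E$ of rank $j-1$ by $\Omega^{j-1}$. Its largest slope is at most the maximum of $\mu_1(\bar E)$ and $(2g-2)(j-1)$. If $\mu_1(\bar E)<(2g-2)(j-1)$, then $h(E)=1$. Applying Lemma 5.1 for $j=n+1,\dots,n'$, we obtain
$$\mathfrak m_n\{\mu_1<(2g-2)(n'-1)\}\le a_{n'}(T)\qquad(n'>n). \tag{5.6}$$

Let $\deg T\le An$ and $B=\lceil A\rceil+g$. Let $\mathcal G$ be the set of bundles of rank $n$ with $\mu_1<(2g-2)(n+B-1)$. By Lemma 5.3, $\mathcal G$ contains the part of $\mathcal C_n$ charged by $\mathfrak m_n$. It also contains $\{h=1\}$. Indeed, if $\mu_1>(2g-2)(n-1)+g$, then Riemann–Roch for the first Harder–Narasimhan subbundle gives $h\ge2$. Hence, by (5.6),
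$$a_n(T)\le\mathfrak m_n(\mathcal G)\le a_{n'}(T)\qquad(n'\ge n+B).$$
In (5.5), the terms with $h=1$ contribute at most $a_n(T)$. The others contribute at most $q^{(1+A)^2}(\mathfrak m_n(\mathcal G)-a_n(T))$. This proves (b). ∎

We record one more consequence:
$$\int|T|^2d\kappa_n=\|T\|^2\qquad\text{if }\deg T<n/2 . \tag{5.7}$$
For $n=1$ this is immediate. Otherwise let $j=\max(\deg T,1)$. The measure $\mathfrak m_j$ has mass $\|T\|^2$, and on its support
$$\mu_1\le(2g-2)(j-1)+\deg T<(2g-2)(n-1).$$
By (5.6), $\mathfrak m_n$ has mass $\|T\|^2$ and is carried by $\{h=1\}$. On this set the $q-1$ terms defining $P_T$ are equal, so $\|P_T\|^2=(q-1)\|T\|^2$. In particular, $\kappa_n$ is a probability measure.

## 6. Estimates for the harmonic weights

### 6.1. Proof of Proposition 3.2

We must show that the noncuspidal part of $\kappa_n$ has mass $o(1)$. We use two preliminary bounds.

First, $\mathcal A_m$ has at most $Cq^{(2g-2)m^2+m}$ orbits. To see this, let $d=(2g-2)m^2+m$. By (2.1) and (3.1), the vectors $(s_D(\pi))_{|D|=d}$ from different orbits are orthogonal. They are nonzero: an effective divisor of degree $d/m$ exists by Riemann–Roch, and it gives a $D$ for which $s_D(\pi)$ is a product of determinants. The number of $D$ of degree $d$ is the coefficient of $u^d$ in $\prod_{j\ge1}Z_X(u^j)$, where $Z_X$ is the zeta function of $X$. This is $O(q^d)$.

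Second, suppose the function $L$ in (2.1) has a pole of order $l\ge0$ at $1/q$. For $1/2\le\rho<1$,
$$\Big|\lim_{u\to1/q}(1-qu)^lL(u)\Big|\ge e^{-Cab(1-\rho)}(1-\rho)^l\,|L(\rho/q)| . \tag{6.1}$$
Indeed, the factors $1-\sqrt q\,\theta u$ and $1-vu$ have bounded logarithmic derivatives on $[0,1/q]$. For the remaining factors we use $|1-v|\le\rho^{-1/2}|1-\rho v|$.

From now on $\rho=1-1/n$. We split according to the largest $n_i$.

*All $n_i\le2n/5$.* By (3.1), $L(\rho/q,\Pi\times\tilde\Pi)\ge1$. So (6.1) gives $L^*(\Pi)\ge n^{-Cn}$. Since $\sum n_i^2\le2n^2/5$, formula (5.2) and the orbit count bound the mass of this part by $n^{Cn}q^{-(g-1)n^2/5}$.

*Some $n_i>2n/5$.* Write $\Pi=\pi\boxplus\Pi'$, with $\pi\in\mathcal A_{n-m}$ and $1\le m<3n/5$. By (5.2), the mass for a given $m$ is at most
$$(q-1)\,q^{-(2g-2)m(n-m)}\iint|L(1/q,\pi\times\tilde\Pi')|^{-2}\,d\omega_{n-m}(\pi)\,d\kappa_m(\Pi'). \tag{6.2}$$
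By (6.1), replacing $1/q$ by $\rho/q$ costs a factor $e^{Cm}$. The dual Cauchy identity gives
$$L(u,\pi\times\tilde\Pi')^{-1}=\sum_dT_d(\pi)u^d\qquad(|u|<1/q),$$
where $T_d\in\mathbf H$ is homogeneous of degree $d$ and $\sum_d\|T_d\|^2u^d=L(u,\Pi'\times\tilde\Pi')$. Proposition 3.1(a) with $h=1+d$, followed by (6.1), yields
$$\int|L(\rho/q,\pi\times\tilde\Pi')|^{-2}d\omega_{n-m}(\pi)\le q\,L(\rho^2/q,\Pi'\times\tilde\Pi')\le n^{Cm}L^*(\Pi').$$
By (5.2) and the orbit count, $\int L^*d\kappa_m\le C^mq^{(g-1)m^2}$. So (6.2) is at most
$$n^{Cm}q^{-(g-1)m(2n-3m)}\le n^{Cm}q^{-mn/5}.$$
The sum over $m$ tends to zero. ∎

### 6.2. Proof of Proposition 3.3

Put $\eta_{x,j}=j^{-1/2}\operatorname{tr}\pi_x^j$ and
$$Y_k=q^{-k}\sum_{j\deg x=k}|\eta_{x,j}|^2,\qquad\text{so that}\qquad L(u,\pi\times\tilde\pi)=\exp\sum_kY_k\,(qu)^k .$$
The sum defining $Y_k$ has $b_k=q^k/k+O(q^{k/2})$ terms. For cuspidal $\pi$ with $e=e(\pi)$, formula (2.1) gives
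$$kY_k=e\,\mathbf 1_{e\mid k}+O(n^2q^{-k/2}). \tag{6.3}$$

Let $K=\lceil4\log_qn\rceil$ and $U=\sum_{k\le K}(Y_k-1/k)$. By (6.3),
$$L^*(\pi)\asymp\frac1e\exp\sum_{k\le K}\Big(Y_k-\frac{e\,\mathbf 1_{e\mid k}}k\Big)\asymp\min(1,K/e)\,\exp U . \tag{6.4}$$

*Lower bound.* By (5.7), for $k\le K$ and large $n$ the variable $Y_k$ has mean $b_kq^{-k}$ and variance $b_kq^{-2k}$ under $\kappa_n$. Hence $\int|U|\,d\kappa_n\le C$. By Proposition 3.2, $U\ge-C$ on a set of $\omega_n$-measure at least $1/2$. On this set $e\le K$ for large $n$, since otherwise $Y_1=\dots=Y_K=0$. So (6.4) gives $\int L^*d\omega_n\ge c$.

*Upper bound.* Let $s_1,\dots,s_K\ge0$ and $d_0\ge2\sup_{\pi\in\mathcal A_n}\sum_kks_kY_k$. Suppose that $t\ge1$ satisfies $s_kt^k<q^k$ for all $k$, and that Proposition 3.1(a) holds with constant $q^2t^d$ for all $d\le d_0$. We claim that
$$\int\exp\Big(\sum_ks_kY_k\Big)d\omega_n\le2q^2\prod_k(1-s_kt^kq^{-k})^{-b_k}. \tag{6.5}$$

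To prove this, expand the exponential as a positive combination of squared moduli of monomials in the $\eta_{x,j}$. For each $\pi$, the mean degree of the monomials, weighted by their contributions, is $\sum ks_kY_k$. By Markov's inequality, the monomials of degree at most $d_0$ carry at least half of the sum. Apply the large sieve to each of them and use $\|\eta_{x,j}^l\|^2=l!$. Summing the resulting geometric series gives (6.5).

We use (6.5) twice. First fix $K_0$, and take $s_k=s_0\le2$ for $k\le K_0$ and $s_k=0$ otherwise. By (6.3), for large $n$ we may take $d_0=C_0n^2$, with $C_0$ independent of $K_0$. Let $\delta<1$ be as in Proposition 3.1(a), and put $t=q^{1-\delta}$ and $s_0=\min(2,q^{\delta/2})>1$. Then
$$\int\exp\Big(s_0\sum_{k\le K_0}Y_k\Big)d\omega_n=O_{K_0}(1). \tag{6.6}$$

Next fix $a>0$. Take a single $k$ with $K_0<k\le K$ and $s_k=ak^2$, the other coefficients being zero. By (6.3) we may take $d_0=Cak^3n^2q^{-k/2}$. Since $(1+d/n)^2\le2+2dd_0/n^2$ for $d\le d_0$, we may take $\log t=O(ak^3q^{-k/2})$. If $K_0$ is large in terms of $a$, then (6.5) gives
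$$\int\exp\big(ak^2(Y_k-1/k)\big)d\omega_n=O_a(1),$$
uniformly in $k$. As $\sum_{k>K_0}k^{-2}\le1$, Hölder's inequality gives
$$\int\exp\Big(a\sum_{K_0<k\le K}(Y_k-1/k)\Big)d\omega_n=O_a(1). \tag{6.7}$$

Choose $1<s<s_0$, then $a=ss_0/(s_0-s)$, and then $K_0$. By Hölder's inequality, (6.6) and (6.7), the integral $\int\exp(sU)\,d\omega_n$ is bounded. By (6.4), so is $\int(L^*)^sd\omega_n$. ∎
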